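\documentclass[aos]{imsart}

\RequirePackage{amsthm,amsmath,amsfonts,amssymb}
\RequirePackage[authoryear]{natbib}
\RequirePackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\startlocaldefs
\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{rem}{Remark}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\endlocaldefs

\begin{document}

\begin{frontmatter}
\title{The Le Cam Distance between Locally Stationary Processes and Bivariate Gaussian White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\runtitle{Le Cam Distance for Locally Stationary Processes}

\begin{abstract}
We consider $n$ observations of a centered Gaussian locally stationary time series whose time-varying spectral density has Sobolev smoothness $s$ and is bounded away from zero and infinity. Butucea, Meister and Rohde showed that, for $s>10$, this experiment is asymptotically equivalent to bivariate white noise whose drift is the log spectral density. We prove that the Le Cam distance between the two experiments has the exact order $\min\{1,n^{-(s-1)/(2s+2)}\}$ for every $s>0$. Thus asymptotic equivalence holds if and only if $s>1$. No periodicity in time is required, and for $s>1$ the same rate holds in Dahlhaus's original model. The upper bound rests on a multiscale Gaussianization scheme on Wiener space, in which the dimension of the parameter may equal the sample size.
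\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $X_0,\ldots,X_{n-1}$ be a centered Gaussian time series whose covariances are driven by an unknown function $f$ of rescaled time $u\in[0,1]$ and frequency $x\in[-\pi,\pi]$,
\begin{equation}\label{eq:theta}
\theta_{t,t'}(f):=\int_{-\pi}^{\pi}e^{i(t-t')x}f(\min\{t,t'\}/n,x)\,dx,\qquad 0\le t,t'<n.
\end{equation}
The resulting experiment is
$$
\mathcal A_n:=\big(\R^n,\mathfrak B(\R^n),\{\N(0,\theta(f)):f\in W(s,L,\rho)\}\big),
$$
where $W(s,L,\rho)$ is a Sobolev ball of smoothness $s$ on which $\rho\le f\le1/\rho$ (see Section \ref{S:LS}). We compare it with the experiment $\mathcal A_n^*$ of observing
$$
dZ(u,x)=\log f(u,x)\,du\,dx+2\sqrt{\pi/n}\,d\mathsf W(u,x),\qquad (u,x)\in[0,1]\times(-\pi,\pi],
$$
for a Brownian sheet $\mathsf W$. \cite{BMR} proved that $\mathcal A_n$ and $\mathcal A_n^*$ are asymptotically equivalent if $s>10$ and $f$ is periodic in time. We know of no later improvement. This paper has two aims.
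\begin{itemize}
\item[(i)] We determine the order of the Le Cam distance for every $s>0$:
$$
\Delta(\mathcal A_n,\mathcal A_n^*)\asymp\min\{1,\eps_n\},\qquad \eps_n:=n^{-(s-1)/(2s+2)}.
$$
In particular, $s>1$ is necessary and sufficient for asymptotic equivalence.
\item[(ii)] We remove the periodicity in time. We also obtain the rate $\eps_n$, for all $s>1$, in the model of \cite{Dahlhaus}, of which \eqref{eq:theta} is an approximation.
\end{itemize}

We say that two families $(P_f)$ and $(Q_f)$ of distributions are \emph{linked with error} $e(f)$ if there are Markov kernels $\mathsf K,\mathsf K'$, not depending on $f$, with $\TV(\mathsf KP_f,Q_f)\le e(f)$ and $\TV(P_f,\mathsf K'Q_f)\le e(f)$ for all $f$. Here $\TV(P,Q)=\sup_E|P(E)-Q(E)|$. Errors add up when links are composed. The distance $\Delta$ of \cite{LeCam} is the infimum of $\sup_fe(f)$ over all links. It bounds the difference of the Bayes risks for any loss with values in $[0,1]$, and asymptotic equivalence means $\Delta\to0$.

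In one dimension, the smoothness threshold $1/2$ appears in regression \citep{BL}, density estimation \citep{Nussbaum} and spectral density estimation for stationary series \citep{GNZ}; see \cite{BZ} for counterexamples at the threshold. \cite{Reiss08} reached $s>d/2$ for Gaussian regression in dimension $d$. Exact orders are rarely known. For density estimation on an interval with H\"older smoothness in $(1/2,1]$, \cite{RSH} found the exact order using Haar wavelet quantile couplings in the style of \cite{BCLZ}. They point out that higher smoothness and higher dimension call for other techniques. Our problem involves both, and the data are dependent.

Section \ref{S:G} develops a Gaussianization scheme for covariance models which takes the place of the central limit theorem in \cite{BMR}. It embeds the data into the process of \cite{Follmer}, as \cite{EMZ} do in their proof of central limit theorems. It then whitens a random design in a triangular fashion, an idea which \cite{Reiss08} used for regression. The explicit isometry of Section \ref{S:iso} appears to be new.

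Section \ref{S:main} treats locally stationary series. The covariance matrix is nearly diagonal in a local cosine basis, as was exploited for estimation by \cite{MPZ}. This leads to a Gaussian scale model, as in \cite{GNZ}. We globalize by a version for dependent data of the two-step sample splitting of \cite{Nussbaum}. Localization in $L_4$ and the use of non-uniform priors in the lower bound follow \cite{RSH}. The basis is constructed in Appendix \ref{A:basis}, and the remaining proofs are collected in Appendix \ref{A:proofs}.

We write $|\cdot|_p$ for the $\ell_p$-norm and $|\cdot|=|\cdot|_2$. For matrices, $\|\cdot\|_{sp}$ and $\|\cdot\|_F$ are the spectral and Frobenius norms, and $\|M\|_{S_4}=\|M^\top M\|_F^{1/2}$ is the Schatten $4$-norm. Constants in $\lesssim$ and $\asymp$ are absolute in Section \ref{S:G}. Afterwards they depend only on $s,L,\rho$ and the order of the moments involved, and $n$ is sufficiently large. We use repeatedly that
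\begin{equation}\label{eq:TV}
\TV\big(\N(\mu,\Sigma),\N(\mu',\Sigma')\big)\lesssim\|\Sigma^{-1}\|_{sp}^{1/2}|\mu-\mu'|+\|\Sigma^{-1}\|_{sp}\|\Sigma-\Sigma'\|_F;
\end{equation}
see (A.4) in \cite{Reiss11}.

\section{Multiscale Gaussianization Scheme}\label{S:G}

Let $M_1,\ldots,M_K$ be symmetric $N\times N$-matrices, orthonormal for the Frobenius inner product, and put $H(\alpha):=\sum_k\alpha_kM_k$ for $\alpha\in\R^K$. We shall link $\N(0,e^{H(\alpha)})$ with the shift model $\N(\alpha,2I)$.

The directions in $\R^K$ are sorted into scales by arbitrary $K\times K$-matrices $S_0,\ldots,S_J$ with $S_J=I$. Put $S_{-1}:=0$, and let $\kappa\ge1$ and $0\le\lambda_0\le\cdots\le\lambda_J$ satisfy
\begin{equation}\label{eq:scales}
\|S_l\|_{sp}\le\kappa,\qquad\Big\|\sum_{k=1}^KH(S_le_k)^2\Big\|_{sp}\le\lambda_l^2,\qquad 0\le l\le J,
\end{equation}
where the $e_k$ are the unit vectors. With $\alpha^{(l)}:=(S_l-S_{l-1})\alpha$, the error will be measured by
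$$
\mathcal R(\alpha):=\sum_{l=0}^J\lambda_l|\alpha^{(l)}|+\kappa\Big(\sum_{l=0}^J\|H(\alpha^{(l)})\|_{S_4}\Big)^2.
$$
Write $H=H(\alpha)$, and note that $\|H\|_{sp}^2\le\|H\|_{S_4}^2\le\mathcal R(\alpha)$. If $\|H\|_{sp}>1/2$, every link has error at most $4\mathcal R(\alpha)$. So assume $\|H\|_{sp}\le1/2$. Then $\|e^H-I-H\|_F\le\|H\|_{S_4}^2$, and by \eqref{eq:TV} we may replace $\N(0,e^H)$ by $\N(0,I+H)$.

\subsection{Embedding into Wiener Space}

Let $\mathbb W$ be the Wiener measure on $C([0,1],\R^N\times\R^K)$, with canonical process $\mathbf X=(X,X')$. Define $\mathbb P_\alpha$ by
$$
\frac{d\mathbb P_\alpha}{d\mathbb W}:=\frac{d\N(0,I+H)}{d\N(0,I)}(X_1).
$$
The endpoint $X_1$ is sufficient for $(\mathbb P_\alpha)$ and has the law $\N(0,I+H)$. Given $X_1$, the path $X$ is a Brownian bridge. Hence, under $\mathbb P_\alpha$,
$$
\xi_t:=X_t/\sqrt t\sim\N(0,I+tH).
$$
The density process of $\mathbb P_\alpha$ is the likelihood ratio of $X_t$, a deterministic multiple of $\exp\{X_t^\top H(I+tH)^{-1}X_t/2\}$. By It\^o's formula and Girsanov's theorem, $\mathbf X$ is under $\mathbb P_\alpha$ a Brownian motion with the drift
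$$
b_t:=\sqrt t\,\big(H(I+tH)^{-1}\xi_t,\,0\big).
$$
To first order this is $\sqrt t\,(G(\xi_t)\alpha,0)$, where $G(x)$ is the $N\times K$-matrix with columns $M_kx$. We have arrived at a linear model with the random design $G(\xi_t)$.

\subsection{An Explicit Isometry}\label{S:iso}

We now replace the design by an isometry. Put $\Xi(x):=G(x)^\top G(x)-I$ and
$$
U(x):=\frac12\sum_{l=0}^J(S_l+S_{l-1})^\top\,\Xi(x)\,(S_l-S_{l-1}).
$$
The sum $U+U^\top=\sum_l(S_l^\top\Xi S_l-S_{l-1}^\top\Xi S_{l-1})$ telescopes to $\Xi$. Therefore
\begin{equation}\label{eq:identity}
(I+U)^\top(I+U)=G^\top G+U^\top U.
\end{equation}
If $(I+U)\beta=0$, then \eqref{eq:identity} gives $U\beta=0$ and hence $\beta=0$. So we may define
$$
V(x):=\begin{pmatrix}G(x)\\U(x)\end{pmatrix}\big(I+U(x)\big)^{-1}.
$$
This matrix is continuous in $x$, and $V^\top V=I$ by \eqref{eq:identity}. Since $V\alpha=(G\alpha,U\alpha)-VU\alpha$,
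\begin{equation}\label{eq:V}
\big|V(x)\alpha-(Hx,0)\big|\le2\,|U(x)\alpha|\qquad\text{for all }x\in\R^N.
\end{equation}
No lower bound on the singular values of $G(x)$ is needed, so there is no restriction on $K$.

\begin{lem}\label{L:U}
If $\|H\|_{sp}\le1/2$, $t\in[0,1]$ and $\xi\sim\N(0,I+tH)$, then $\E|U(\xi)\alpha|^2\le9\,\mathcal R(\alpha)^2$.
\end{lem}

\subsection{Comparison with the Gaussian Shift}

By L\'evy's theorem, $\int_0^\cdot V(\xi_t)^\top d\mathbf X_t$ is a Brownian motion under $\mathbb W$. Thus
$$
T:=2\int_0^1\sqrt t\,V(\xi_t)^\top d\mathbf X_t
$$
has the law $\N(0,2I)$ under $\mathbb W$. Define $\mathbb Q_\alpha$ by $d\mathbb Q_\alpha/d\mathbb W:=\exp(\alpha^\top T/2-|\alpha|^2/4)$. Then $T$ is sufficient for $(\mathbb Q_\alpha)$ and has the law $\N(\alpha,2I)$. Under $\mathbb Q_\alpha$ the drift of $\mathbf X$ is $\sqrt t\,V(\xi_t)\alpha$. The Kullback--Leibler divergence of $\mathbb P_\alpha$ from $\mathbb Q_\alpha$ therefore equals
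$$
\frac12\int_0^1\E_{\mathbb P_\alpha}\big|b_t-\sqrt t\,V(\xi_t)\alpha\big|^2dt.
$$
We have
$$
\E_{\mathbb P_\alpha}\big|H(I+tH)^{-1}\xi_t-H\xi_t\big|^2=t^2\,\tr\big(H^4(I+tH)^{-1}\big)\le2\|H\|_{S_4}^4.
$$
Together with \eqref{eq:V}, Lemma \ref{L:U} and Pinsker's inequality, this gives $\TV(\mathbb P_\alpha,\mathbb Q_\alpha)\lesssim\mathcal R(\alpha)$. By sufficiency, $(\mathbb P_\alpha)$ and $(\mathbb Q_\alpha)$ are linked without error to the laws of $X_1$ and of $T$, respectively. We have obtained the following result.

\begin{theo}\label{T:G}
Under \eqref{eq:scales}, the families $\N(0,e^{H(\alpha)})$ and $\N(\alpha,2I)$, $\alpha\in\R^K$, are linked with error $C\mathcal R(\alpha)$ for an absolute constant $C$.
\end{theo}

\section{The Distance between Locally Stationary Time Series and Bivariate White Noise}\label{S:main}

\subsection{Locally Stationary Time Series}\label{S:LS}

Let $\mathbb T^2:=(\R/2\mathbb Z)\times(\R/2\pi\mathbb Z)$. By $H^s$ we denote the space of restrictions to $[0,1]\times[-\pi,\pi]$ of functions in the Sobolev space $H^s(\mathbb T^2)$, with the quotient norm. Its elements need not be periodic in $u$. For $L>0$ and $\rho\in(0,1)$, the class $W=W(s,L,\rho)$ consists of the continuous real functions $f$ which are even in $x$ and satisfy
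$$
\|f-1\|_{H^s}\le L,\qquad\rho\le f\le1/\rho.
$$
For suitable $L$ it contains the periodic class of \cite{BMR}. Functions for which $\theta(f)$ is not a covariance matrix are discarded; by \eqref{eq:pos} below, there are none if $s>1$ and $n$ is large. Functions which are even in $x$ are identified with functions on $\Omega:=[0,1]\times[0,\pi]$. All $L_p$-norms $\|\cdot\|_p$ refer to uniform probability measures.

We assume $s>1$ until the end of Section \ref{S:glob}. Then $H^s$ is an algebra. Moreover, $\|F\circ h\|_{H^s}\lesssim\|h\|_{H^s}$ for a fixed smooth $F$ with $F(0)=0$ and real $h$ in a bounded subset of $H^s$ \citep[Chapters 4 and 5]{RS}. In particular, $\log f$ and $\sqrt{f-\rho/2}$ are bounded in $H^s$, uniformly over $W$.

Fix a linear extension operator to $\mathbb T^2$ which acts on $u$ only and is bounded on $H^s$ and on all $L_p$, for example a higher-order reflection followed by a cutoff. Let $\Pi_lh$, $l\ge0$, be the convolution of the extension of $h$ with the product de la Vall\'ee Poussin kernel of order $2^l$. Put $\Pi_{-1}:=0$ and $h^{[l]}:=\Pi_lh-\Pi_{l-1}h$. These are trigonometric polynomials of degree at most $2^{l+1}$, whose norms we take over $\mathbb T^2$. We have $h=\sum_lh^{[l]}$ and
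\begin{equation}\label{eq:LP}
\|\Pi_lh\|_p\lesssim\|h\|_p,\qquad\|\Pi_lh\|_\infty\lesssim2^l\|h\|_2,\qquad\|h^{[l]}\|_2\lesssim2^{-ls}\|h\|_{H^s}.
\end{equation}
Discretization errors will be controlled by the Besov norm
$$
\|h\|_*:=\sum_{l\ge0}2^l\|h^{[l]}\|_2,
$$
which is bounded on $W$. Put $\nu_n:=n^{1/(2s+2)}$ and $\sigma_n:=\nu_n^{-s}=\nu_n/\sqrt n$, so that $\eps_n=\nu_n\sigma_n=\sqrt n\,\sigma_n^2$. For $f,f_0\in W$ and $g=\log f-\log f_0$, define
$$
d(f,f_0):=1+\sigma_n^{-1}\sum_{l\ge0}\|g^{[l]}\|_4.
$$
Then $\|f-f_0\|_2\lesssim\|g\|_2\lesssim\sigma_nd(f,f_0)$. By \eqref{eq:LP}, $\|h\|_*\lesssim\nu_n\|h\|_2+\nu_n^{1-s}\|h\|_{H^s}$. Hence
\begin{equation}\label{eq:d}
\|g\|_*+\|f-f_0\|_*\lesssim\eps_n\,d(f,f_0).
\end{equation}

In the model of \cite{Dahlhaus}, the covariances are
\begin{equation}\label{eq:Dahl}
\vartheta^n_{t,t'}=\int_{-\pi}^\pi e^{i(t-t')x}A^0_{t,n}(x)\overline{A^0_{t',n}(x)}\,dx,\qquad1\le t,t'\le n,
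\end{equation}
and the spectral density is $f=|A|^2$. The complex transfer functions $A^0_{t,n}$ and $A$ turn into their conjugates under $x\mapsto-x$, and
\begin{equation}\label{eq:A0}
\sup_{t,x}|A^0_{t,n}(x)-A(t/n,x)|\le L/n.
\end{equation}

\begin{lem}\label{L:Dahl}
Under \eqref{eq:A0}, $\|\vartheta^n-\theta(|A|^2)\|_F=o(\eps_n)$, uniformly in $A^0$ and in $A$ from a bounded subset of $H^s$.
\end{lem}

We apply the lemma to $A=\sqrt{f-\rho/2}$ and $A^0_{t,n}=A(t/n,\cdot)$. As $\vartheta^n$ is positive semi-definite and $\theta(f)=\pi\rho I+\theta(A^2)$, it follows that
\begin{equation}\label{eq:pos}
\theta(f)\succeq\rho I\qquad\text{for all }f\in W.
\end{equation}

\subsection{Approximate Diagonalization}

For $k=0,1,2$, let $\Lambda_k$ be the set of $i\in\{1,\ldots,n\}$ with $i\equiv k\pmod3$, and put $\Lambda_+:=\Lambda_1\cup\Lambda_2$. Appendix \ref{A:basis} provides an orthogonal matrix $B$ and points $z_1,\ldots,z_n\in\Omega$, both independent of $f$. We write
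$$
\Sigma_h:=B^\top\theta(h)B/(2\pi),\qquad D_h:=\diag\big(h(z_1),\ldots,h(z_n)\big).
$$

\begin{lem}\label{L:diag}
Let $h$ be real, continuous and even in $x$, with $\|h\|_*<\infty$.

\noindent(a) We have $\|\Sigma_h\|_{sp}+\|D_h\|_{sp}+\|\Sigma_h-D_h\|_F\lesssim\|h\|_*$.

\noindent(b) For each $\Lambda\in\{\Lambda_0,\Lambda_1,\Lambda_2,\Lambda_+\}$ there is a partition $(Q_i)_{i\in\Lambda}$ of $\Omega$ into sets of equal measure, not depending on $h$, such that
$$
\Big\|h-\sum_{i\in\Lambda}h(z_i){\bf 1}_{Q_i}\Big\|_2\lesssim n^{-1/2}\|h\|_*.
$$
\end{lem}

Thus $\mathcal A_n$ amounts to observing $Y\sim P_f:=\N(0,\Sigma_f)$. By \eqref{eq:pos} and part (a), the eigenvalues of $\Sigma_f$ are bounded away from zero and infinity. The remainder $\Sigma_f-D_f$ is bounded in Frobenius norm, but it need not tend to zero. It will have to be estimated and removed.

\subsection{Pilot Estimator}

Let $\mathcal Z_N$ be the experiment of observing
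$$
Z(\phi)=\langle\log f,\phi\rangle+\sqrt{2/N}\,\mathsf W(\phi),\qquad\phi\in L_2(\Omega),
$$
where $\mathsf W$ is now isonormal on $L_2(\Omega)$. Since $f$ is even, $\mathcal A_n^*$ is equivalent to $\mathcal Z_n$. By sufficiency, $\mathcal Z_{N+N'}$ is equivalent to $\mathcal Z_N\otimes\mathcal Z_{N'}$. The following estimator is a constrained multiscale fit in the spirit of \cite{Nemirovski}.

\begin{lem}\label{L:pilot}
Suppose that a process $\tilde Z(\phi)$, linear in $\phi\in L_2(\Omega)$, is observed, and that for every $p\ge2$,
\begin{equation}\label{eq:regular}
\sup_{f\in W}\big(\E_f|\tilde Z(\phi)-\langle\log f,\phi\rangle|^p\big)^{1/p}\lesssim n^{-1/2}\|\phi\|_2.
\end{equation}
Then for every $q\ge1$ there is an estimator $\hat f$, with values in a countable subset of $W$, such that $\sup_{f\in W}\E_f\,d(f,\hat f)^q\lesssim1$.
\end{lem}

Condition \eqref{eq:regular} holds in $\mathcal Z_N$ if $N\asymp n$. Under $P_f^\circ:=\N(0,D_f)$ it also holds for
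\begin{equation}\label{eq:logper}
\tilde Z(\phi):=\sum_{i\in\Lambda_k}\big(\log Y_i^2-\E\log\chi_1^2\big)\langle{\bf 1}_{Q_i},\phi\rangle,\qquad k=1,2.
\end{equation}
Indeed, the bracket equals $\log f(z_i)$ plus i.i.d.\ centered errors with finite moments of all orders, and $\sum_i\langle{\bf 1}_{Q_i},\phi\rangle^2\lesssim n^{-1}\|\phi\|_2^2$. The Marcinkiewicz--Zygmund inequality bounds the stochastic error, and Lemma \ref{L:diag}(b) bounds the bias.

Moment bounds pass from $P_f^\circ$ to $P_f$ by the next lemma.

\begin{lem}\label{L:change}
There is $q=q(s,L,\rho)<\infty$ such that $\E_{P_f}|F|\lesssim(\E_{P_f^\circ}|F|^q)^{1/q}$ for all $f\in W$ and all measurable $F$.
\end{lem}

\subsection{Localized Experiments}\label{S:loc}

Let $\Lambda\in\{\Lambda_0,\Lambda_+\}$ and $N=|\Lambda|$. In this subsection, $D_h$ stands for its $\Lambda\times\Lambda$-block. Consider covariance matrices $C_f=D_f+F_f$, $f\in W$, whose eigenvalues are bounded away from zero and infinity, and for which
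\begin{equation}\label{eq:F}
\|F_f\|_F\lesssim1,\qquad\|F_f-F_{f_0}\|_F\lesssim\|f-f_0\|_*\qquad(f,f_0\in W).
\end{equation}
Fix $f_0\in W$, and put $g:=\log f-\log f_0$ and $v:=(g(z_i))_{i\in\Lambda}$. We link $\N(0,C_f)$ with $\mathcal Z_N$ in three steps.

First, multiply the observation by $C_{f_0}^{-1/2}$. The covariance matrix becomes
$$
I+C_{f_0}^{-1/2}\big(D_{f-f_0}+F_f-F_{f_0}\big)C_{f_0}^{-1/2}.
$$
A Lipschitz function of a symmetric matrix is Lipschitz in Frobenius norm, so $\|C_{f_0}^{-1/2}-D_{f_0}^{-1/2}\|_F\lesssim1$. Also $\|D_{f-f_0}\|_{sp}\lesssim\|f-f_0\|_*$. Hence the displayed matrix is within Frobenius distance $O(\|f-f_0\|_*)$ of $I+D_{f-f_0}D_{f_0}^{-1}=e^{\diag(v)}$. By \eqref{eq:TV}, we may pass to $\N(0,e^{\diag(v)})$ with an error of this order.

Second, apply Theorem \ref{T:G} with $K=N$ and $H(v)=\diag(v)$. Let $\iota w:=\sum_iw_i{\bf 1}_{Q_i}$, and let $\av(h)$ be the vector of the averages of $h$ over the $Q_i$. Then
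$$
\av(\iota w)=w,\qquad\|\iota w\|_2=N^{-1/2}|w|,\qquad|\av(h)|_p\lesssim N^{1/p}\|h\|_p.
$$
Choose $J$ with $2^J\asymp\sqrt n$, and set $S_lw:=\av(\Pi_l\iota w)$ for $l<J$ and $S_J:=I$. For diagonal matrices, the second condition in \eqref{eq:scales} says that $|S_lw|_\infty\le\lambda_l|w|$ for all $w$. By \eqref{eq:LP}, we can take $\kappa\asymp1$ and $\lambda_l\asymp2^l/\sqrt n$.

The function $e:=\iota v-g$ satisfies $\|e\|_2\lesssim n^{-1/2}\|g\|_*$ by Lemma \ref{L:diag}(b). We have $v^{(l)}=\av(g^{[l]})+w_l$, where
$$
w_l=\av(e^{[l]})\quad(l<J),\qquad w_J=\av\Big(e-\Pi_{J-1}e+\sum_{l>J}g^{[l]}\Big).
$$
For all $l\le J$, \eqref{eq:LP} yields $|w_l|\lesssim\|g\|_*$ and $|w_l|_\infty\lesssim\lambda_l\|g\|_*$. Hence $|w_l|_4\lesssim\lambda_l^{1/2}\|g\|_*$. Summing the geometric series, we obtain
$$
\sum_l\lambda_l|v^{(l)}|\lesssim\|g\|_*,\qquad\sum_l|v^{(l)}|_4\lesssim n^{1/4}\sum_l\|g^{[l]}\|_4+\|g\|_*.
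$$
By \eqref{eq:d} and $\sqrt n\sigma_n^2=\eps_n$, it follows that $\mathcal R(v)\lesssim\eps_nd(f,f_0)^2$.

Third, $\N(v,2I)$ is the law of the cell averages of white noise with drift $\iota v$ and noise level $\sqrt{2/N}$, and these averages are sufficient. Changing the drift from $\iota v$ to $g$ costs $O(\sqrt N\|e\|_2)=O(\|g\|_*)$ in total variation. Adding the known function $\log f_0$ gives $\mathcal Z_N$. In view of \eqref{eq:d}, we have shown the following.

\begin{lem}\label{L:local}
Under the above assumptions and for each $f_0\in W$, the family $\N(0,C_f)$, $f\in W$, is linked with $\mathcal Z_N$ with error $O(\eps_nd(f,f_0)^2)$.
\end{lem}

\subsection{Globalization}\label{S:glob}

Split $Y$ into the blocks $Y_+$ and $Y_0$ indexed by $\Lambda_+$ and $\Lambda_0$, and split matrices accordingly. Let $\mathcal B_n$ be the experiment in which $Y_+$ is observed together with an independent observation $Z_0$ from $\mathcal Z_{|\Lambda_0|}$.

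We first link $\mathcal A_n$ with $\mathcal B_n$. Put $E_f:=\Sigma_f-D_f$. Given $Y_+$, the vector $Y_0$ has the law $\N(R_fY_+,C_f)$, where
$$
R_f=(E_f)_{0+}\big((\Sigma_f)_{++}\big)^{-1},\qquad C_f=(D_f)_{00}+(E_f)_{00}-R_f(E_f)_{+0}.
$$
The maps $f\mapsto\Sigma_f$ and $f\mapsto E_f$ are linear. Lemma \ref{L:diag}(a) and the resolvent identity therefore give
\begin{equation}\label{eq:R}
\|R_f\|_F\lesssim1,\qquad\|R_f-R_{f_0}\|_F\lesssim\|f-f_0\|_*.
\end{equation}
Consequently $C_f$ satisfies \eqref{eq:F}. As a Schur complement, it inherits the eigenvalue bounds of $\Sigma_f$.

Let $q$ be as in Lemma \ref{L:change}. For $k=1,2$, let $\hat f_k$ be the estimator of Lemma \ref{L:pilot} for the exponent $2q$, based on \eqref{eq:logper}. It depends only on $(Y_i)_{i\in\Lambda_k}$, and Lemma \ref{L:change} gives $\E_{P_f}d(f,\hat f_k)^2\lesssim1$. Let $Y^{(k)}$ be $Y_+$ with the coordinates outside $\Lambda_k$ set to zero. We estimate the conditional mean crosswise, by
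$$
\hat\mu:=R_{\hat f_2}Y^{(1)}+R_{\hat f_1}Y^{(2)}.
$$
Under $P_f^\circ$, the Gaussian vector $Y^{(1)}$ is independent of $\hat f_2$. By \eqref{eq:R} and \eqref{eq:d},
$$
\E_{P_f^\circ}\big|(R_{\hat f_2}-R_f)Y^{(1)}\big|^q\lesssim\E_{P_f^\circ}\|R_{\hat f_2}-R_f\|_F^q\lesssim\eps_n^q.
$$
The same holds with the indices exchanged. Hence $\E_{P_f}|\hat\mu-R_fY_+|\lesssim\eps_n$ by Lemma \ref{L:change}.

Both kernels leave $Y_+$ unchanged. In one direction, we apply the kernel of Lemma \ref{L:local} with $f_0=\hat f_1$ to $Y_0-\hat\mu$. In the other, we apply the reverse kernel to $Z_0$ and add $\hat\mu$. Measurability is clear because $\hat f_1$ takes countably many values. Conditioning on $Y_+$ and using \eqref{eq:TV}, we find
$$
\Delta(\mathcal A_n,\mathcal B_n)\lesssim\sup_{f\in W}\E_{P_f}\big[\,|\hat\mu-R_fY_+|+\eps_nd(f,\hat f_1)^2\big]\lesssim\eps_n.
$$

Next we link $\mathcal B_n$ with $\mathcal Z_{|\Lambda_+|}\otimes\mathcal Z_{|\Lambda_0|}$, which is equivalent to $\mathcal A_n^*$. This time the kernels leave $Z_0$ unchanged. From $Z_0$ we compute the estimator $\hat f_0$ of Lemma \ref{L:pilot} for the exponent $2$. In both experiments it is independent of the other component. The matrices $(\Sigma_f)_{++}$ satisfy \eqref{eq:F}, so Lemma \ref{L:local} applies with $f_0=\hat f_0$. The error is of order $\eps_n\E_fd(f,\hat f_0)^2\lesssim\eps_n$. This establishes the upper bound.

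\begin{theo}\label{T:up}
For all $s>1$, $L>0$ and $\rho\in(0,1)$, we have $\Delta(\mathcal A_n,\mathcal A_n^*)\lesssim\eps_n$.
\end{theo}

\subsection{Lower Bound}\label{S:low}

Now let $s>0$ be arbitrary. A binary Gaussian shift experiment is invariant under exchanging the two hypotheses, whereas a binary covariance experiment is not. We accumulate this asymmetry over many cells of the time-frequency plane.

Fix a smooth $\psi\not\equiv0$ with values in $[0,1]$ and support in $(1/4,3/4)$. For a small constant $c_0>0$, put
$$
\nu:=\lfloor c_0n^{1/(2s+2)}\rfloor,\quad a:=\nu/\sqrt n,\quad n':=\lfloor n/\nu\rfloor,\quad K:=\min\{\nu^2,\lfloor a^{-2}\rfloor\}.
$$
Then $a\to0$, $n'/\nu\asymp a^{-2}$ and $a\sqrt K\asymp\min\{1,\eps_n\}$. Choose $K$ pairs $k=(r,q)$ from $\{0,\ldots,\nu-1\}^2$. With $\psi_r(u):=\psi(nu/n'-r)$ and $\chi_q(x):=\psi(\nu|x|/\pi-q)$, define
$$
f_\omega(u,x):=1+a\sum_{k=(r,q)}\omega_k\,\psi_r(u)\chi_q(x)^2,\qquad\omega\in\{0,1\}^K.
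$$
The summands have disjoint supports, and $f_\omega$ extends smoothly with period $1$ in $u$. The derivatives of order $j$ of $f_\omega-1$ are $O(a\nu^j)$. By interpolation, its periodic Sobolev norm of order $s$ is $O(a\nu^s)=O(c_0^{s+1})$. For small $c_0$, all $f_\omega$ thus belong to $W$, and also to the periodic class of \cite{BMR}.

\begin{lem}\label{L:block}
There are positive semi-definite matrices $H_k$ with mutually orthogonal ranges such that $\|H_k\|_{sp}\le a$, $\tr H_k^2\lesssim1$, $\tr H_k^3\gtrsim a$ and, for all $\omega$,
$$
\Big\|\theta(f_\omega)/(2\pi)-I-\sum_k\omega_kH_k\Big\|_F\lesssim a^2\sqrt K.
$$
\end{lem}

Since $a^2\sqrt K\le a$, the matrices $\theta(f_\omega)$ are positive definite. By \eqref{eq:TV}, the restriction of $\mathcal A_n$ to $\{f_\omega\}$ is within Le Cam distance $O(a^2\sqrt K)$ of the product $\mathcal P$ of the binary experiments $\{\N(0,I),\N(0,I+H_k)\}$. Let $r_k(p)$ be the Bayes error in the $k$th factor when $\omega_k=1$ has prior probability $p$.

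\begin{lem}\label{L:asym}
For each $k$ there is $p_k\in(0,1)$ with $r_k(1-p_k)-r_k(p_k)\gtrsim a$.
\end{lem}

\begin{lem}\label{L:Ber}
Let $S$ and $S'$ be sums of $K$ independent Bernoulli variables with parameters $\beta_k$ and $\beta_k'\ge\beta_k+\delta$, where $0<\delta\le K^{-1/2}$. Then $\mathbb P(S'\ge\tau)-\mathbb P(S\ge\tau)\ge\delta\sqrt K/16$ for some integer $\tau$.
\end{lem}

Consider the loss ${\bf 1}\{\sum_k|\hat\omega_k-\omega_k|\ge\tau\}$ in a product of binary experiments with a product prior. Given the data, the $\omega_k$ are independent, and the coordinatewise Bayes rule minimizes all conditional error probabilities at once. It is therefore a Bayes rule for this loss. Its errors are independent Bernoulli variables whose parameters are the coordinatewise Bayes errors. By Lemmas \ref{L:asym} and \ref{L:Ber}, for some $\tau$ the Bayes risks in $\mathcal P$ under the priors $(p_k)_k$ and $(1-p_k)_k$ differ by at least a constant times $a\sqrt K$.

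On the other hand, the supports of the bumps are disjoint, so the restriction of $\mathcal A_n^*$ to $\{f_\omega\}$ is equivalent to a product of binary Gaussian shifts. There the two Bayes risks are equal. Hence, for some constants $c,C>0$,
$$
\Delta(\mathcal A_n,\mathcal A_n^*)\ge c\,a\sqrt K-Ca^2\sqrt K.
$$
As $a\to0$, and as the form of the logarithm played no role, we obtain the lower bound.

\begin{theo}\label{T:low}
For all $s>0$, $L>0$ and $\rho\in(0,1)$, we have $\Delta(\mathcal A_n,\mathcal A_n^*)\gtrsim\min\{1,\eps_n\}$. This remains true if the drift $\log f$ is replaced by $\Phi_n(f)$ for any continuous functions $\Phi_n:(0,\infty)\to\R$.
\end{theo}

\subsection{Connecting the Bounds}

Let $\mathcal D_n$ be the experiment of observing $\N(0,\vartheta^n)$ with $\vartheta^n$ from \eqref{eq:Dahl}. Its parameter $(A,A^0)$ is subject to \eqref{eq:A0}, $\|A-1\|_{H^s}\le L$ and $\rho\le|A|^2\le1/\rho$. Let $\mathcal D_n^*$ be the white noise experiment with $f=|A|^2$ on the same parameter set, and let $s>1$.

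Then $|A|^2\in W(s,L',\rho)$ for some $L'$. By Lemma \ref{L:Dahl}, \eqref{eq:pos} and \eqref{eq:TV}, replacing $\vartheta^n$ by $\theta(|A|^2)$ costs $o(\eps_n)$. Conversely, if $L''$ is small, every $f\in W(s,L'',\rho)$ yields the admissible parameter $A=\sqrt f$, $A^0_{t,n}=A(t/n,\cdot)$. So both bounds carry over to $\mathcal D_n$, and Theorems \ref{T:up} and \ref{T:low} give our main result.

\begin{theo}\label{T:main}
Let $s>0$, $L>0$ and $\rho\in(0,1)$. Both on $W(s,L,\rho)$ and on the periodic class of \cite{BMR},
$$
\Delta(\mathcal A_n,\mathcal A_n^*)\asymp\min\big\{1,\,n^{-(s-1)/(2s+2)}\big\}.
$$
In particular, $\mathcal A_n$ and $\mathcal A_n^*$ are asymptotically equivalent if and only if $s>1$. For $s>1$ we also have $\Delta(\mathcal D_n,\mathcal D_n^*)\asymp n^{-(s-1)/(2s+2)}$.
\end{theo}

\begin{rem}
Theorem \ref{T:G} is useful only near a known covariance matrix, and our globalization relies on the time-frequency structure. We make no claim about the best growth condition on the dimension in the global theorem of \cite{BMR} for general linear covariance models.
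\end{rem}

\appendix

\section{The Local Cosine Basis}\label{A:basis}

We use the discrete form of the basis of \cite{CM}. Let $m:=\lfloor\sqrt n\rfloor$ and $R:=\lfloor n/m\rfloor$. Put $t_r:=rm-1/2$ for $0\le r<R$ and $t_R:=n-1/2$, so that $m_r:=t_{r+1}-t_r\in[m,2m)$. For $0\le k<m_r$ and $t\in\mathbb Z$, define
$$
x_{r,k}:=\pi(k+1/2)/m_r,\qquad c_{r,k}(t):=\sqrt{2/m_r}\,\cos\big(x_{r,k}(t-t_r)\big).
$$
On the integers in the block $(t_r,t_{r+1})$, these functions form the orthonormal cosine basis of type IV. They are even about $t_r$ and odd about $t_{r+1}$. Hence they are also orthonormal on every translate of the block by a multiple of $m_r$.

Let $\gamma(y):=\sin(\pi(1+y)/4)$ for $|y|\le1$, continued by $0$ to the left and by $1$ to the right, so that $\gamma(y)^2+\gamma(-y)^2=1$. Define the windows
$$
w_r(t):=\gamma\big(2(t-t_r)/m\big)\,\gamma\big(2(t_{r+1}-t)/m\big),\qquad t\in\mathbb Z.
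$$
The first factor is replaced by ${\bf 1}\{t\ge0\}$ if $r=0$, and the second by ${\bf 1}\{t<n\}$ if $r=R-1$. Put $b_{r,k}:=w_rc_{r,k}\in\R^n$.

For $0<r<R$ and half-integers $0<y<m/2$, rotate the coordinate plane of $t_r+y$ and $t_r-y$ by the angle with cosine $\gamma(2y/m)$ and sine $\gamma(-2y/m)$. These planes are mutually orthogonal. By the symmetries of $c_{r,k}$, the product of the rotations maps $c_{r,k}{\bf 1}_{(t_r,t_{r+1})}$ to $b_{r,k}$. Thus the $b_{r,k}$ are orthonormal, and we take them as the columns of $B$.

With $u_r:=(t_r+1/2)/n$, we attach to $b_{r,k}$ the point $z_{r,k}:=(u_r,x_{r,k})$ and the cell
$$
[u_r,u_{r+1})\times[\pi k/m_r,\pi(k+1)/m_r).
$$
Each cell has measure $1/n$ and diameter $O(n^{-1/2})$. We enumerate the pairs $(r,k)$ by increasing $r$, with $k$ increasing for even $r$ and decreasing for odd $r$. Consecutive cells then touch.

\section{Proofs of the Lemmata}\label{A:proofs}

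We need the following standard inequality. Let $h$ be a trigonometric polynomial of degree at most $\nu$ on a torus of dimension $d\in\{1,2\}$. If every ball of radius $\delta\le1$ contains $O(1)$ of the points $y_i$, then
\begin{equation}\label{eq:sieve}
\sum_i|h(y_i)|^2\lesssim(\delta^{-1}+\nu)^d\,\|h\|_2^2.
\end{equation}
It follows from the embedding $H^2\subset L_\infty$ on cubes of side $(\delta^{-1}+\nu)^{-1}$ and Bernstein's inequality. The Fourier coefficients in the frequency variable are written $h_j(u):=(2\pi)^{-1}\int e^{ijx}h(u,x)\,dx$, and $\Theta(h):=\theta(h)/(2\pi)$. Thus $\Theta(h)$ has the entries $h_{t-t'}(\min\{t,t'\}/n)$.

\medskip
\noindent{\it Proof of Lemma \ref{L:U}}: Let $S\in\{S_l,S_{l-1}\}$ and $\beta=\alpha^{(l)}$. The $k$th coordinate of $S^\top\Xi(\xi)\beta$ is
$$
\xi^\top H(Se_k)H(\beta)\xi-\tr\big(H(Se_k)H(\beta)\big).
$$
Since $\|I+tH\|_{sp}\le3/2$, its variance is at most $\frac92\|H(Se_k)H(\beta)\|_F^2$. By \eqref{eq:scales}, these variances sum to at most $\frac92\lambda_l^2|\beta|^2$. The mean vector is $tS^\top w$ with $w_k=\tr(M_kH(\beta)H)$. By the inequalities of Bessel and H\"older, $|w|\le\|H(\beta)H\|_F\le\|H(\beta)\|_{S_4}\|H\|_{S_4}$. Hence
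$$
\big(\E|S^\top\Xi(\xi)\alpha^{(l)}|^2\big)^{1/2}\le3\lambda_l|\alpha^{(l)}|+\kappa\|H(\alpha^{(l)})\|_{S_4}\|H\|_{S_4}.
$$
Now sum over $l$ and use $\|H\|_{S_4}\le\sum_l\|H(\alpha^{(l)})\|_{S_4}$.\hfill$\square$

\medskip
\noindent{\it Proof of Lemma \ref{L:diag}}: By linearity and the definition of $\|\cdot\|_*$, it suffices to treat a trigonometric polynomial $h$ of degree at most $\nu\ge1$, with $\nu\|h\|_2$ in place of $\|h\|_*$.

(a) Each diagonal of $\Theta(h)$ is a weighted shift. So $\|\Theta(h)\|_{sp}$, like $\|h\|_\infty$, is at most the sum of the absolute Fourier coefficients of $h$, which is $O(\nu\|h\|_2)$.

If $\nu>m$, then \eqref{eq:sieve} gives $\|\Theta(h)\|_F^2\lesssim(n+\nu)\|h\|_2^2$ and $\|D_h\|_F^2\lesssim(\sqrt n+\nu)^2\|h\|_2^2$. Both are $O(\nu^2\|h\|_2^2)$.

Let $\nu\le m$. Since $h_j=h_{-j}$, we have $\sum_jh_j(u_r)c_{r,k}(t+j)=h(z_{r,k})c_{r,k}(t)$. For $0\le t<n$, it follows that
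$$
\big(\Theta(h)b_{r,k}-h(z_{r,k})b_{r,k}\big)(t)=\sum_{|j|\le\nu}(d'_{r,t,j}+d''_{r,t,j})\,c_{r,k}(t+j),
$$
where
\begin{align*}
d'_{r,t,j}&:=\big[h_j(\min\{t,t+j\}/n)-h_j(u_r)\big]w_r(t+j),\\
d''_{r,t,j}&:=h_j(u_r)\big[w_r(t+j)-w_r(t)\big].
\end{align*}
For fixed $t$, the integers $t+j$ meet at most three translates of the $r$th block. Bessel's inequality for the sum over $k$ therefore gives
$$
\|\Sigma_h-D_h\|_F^2\lesssim\sum_{r,t,j}\big(|d'_{r,t,j}|^2+|d''_{r,t,j}|^2\big).
$$
For fixed $r$ and $j$, the term $d'_{r,t,j}$ vanishes for all but $O(m)$ values of $t$. It is bounded by a constant times $n^{-1/2}|\partial_uh_j(y_{r,j})|$ for some point $y_{r,j}$ with $|y_{r,j}-u_r|\lesssim n^{-1/2}$. By \eqref{eq:sieve}, these terms contribute $O(mn^{-1}\sqrt n\,\|\partial_uh\|_2^2)=O(\nu^2\|h\|_2^2)$. Moreover,
$$
\sum_t|w_r(t+j)-w_r(t)|^2\lesssim\nu^2/m+\nu\,{\bf 1}\{r\in\{0,R-1\}\}.
$$
By \eqref{eq:sieve}, $\sum_rh_j(u_r)^2\lesssim\sqrt n\,\|h_j\|_2^2$ and $\|h_j\|_\infty^2\lesssim\nu\|h_j\|_2^2$. So the terms $d''$ also contribute $O(\nu^2\|h\|_2^2)$.

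(b) Write $\Lambda=\{i_1<\cdots<i_N\}$, so that $i_j=jn/N+O(1)$. Cut the chain of cells into $N$ consecutive pieces of measure $1/N$, slicing cells where necessary, and call the $j$th piece $Q_{i_j}$. All points of $Q_i$ are within distance $O(n^{-1/2})$ of $z_i$. Since $N\asymp n$, it suffices to show that
$$
\sum_{i\in\Lambda}|h(y_i)-h(z_i)|^2\lesssim\nu^2\|h\|_2^2\qquad\text{for all }y_i\in Q_i.
$$
For $\nu>m$ this follows directly from \eqref{eq:sieve}. For $\nu\le m$, use the mean value theorem and apply \eqref{eq:sieve} to $\nabla h$.\hfill$\square$

\medskip
\noindent{\it Proof of Lemma \ref{L:Dahl}}: Let $\tilde\vartheta$ be the matrix \eqref{eq:Dahl} with $A((t-1)/n,\cdot)$ in place of $A^0_{t,n}$, indexed from $0$ to $n-1$. The difference $\tilde\vartheta-\theta(|A|^2)$ is symmetric with zero diagonal. For $j\ge1$, its $(t+j,t)$-entry is
$$
\int_{-\pi}^\pi e^{ijx}\big[A((t+j)/n,x)-A(t/n,x)\big]\overline{A(t/n,x)}\,dx.
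$$
Decompose the first factor into the pieces $P=A^{[l]}$ and the second into the pieces $P'=A^{[l']}$. Put $\nu=2^{\max\{l,l'\}}$ and $\nu'=2^{\min\{l,l'\}}$. In terms of the Fourier coefficients on $\mathbb T^2$, the pair $(P,P')$ contributes
$$
2\pi\sum_{p,q:\,q_2-p_2=j}\hat P_p\,\overline{\hat P'_q}\,\big(e^{i\pi p_1j/n}-1\big)\,e^{i\pi(p_1-q_1)t/n}.
$$
The bracket is $O(\min\{1,\nu^2/n\})$. We apply \eqref{eq:sieve} to the sum over $t$, and then Young's convolution inequality with the $\ell_1$-norm on the piece of lower degree. The Frobenius norm of the contribution is thus bounded by a constant times
$$
(n+\nu)^{1/2}\min\{1,\nu^2/n\}\,\nu'\,\|P\|_2\|P'\|_2\lesssim(n+\nu)^{1/2}\min\{1,\nu^2/n\}\,\nu^{-s}(\nu')^{1-s}.
$$
As $s>1$, the sum over $\nu'$ converges, and we can choose $\eta$ with $s/(s+1)<\eta<\min\{1,s/2\}$. Using $\min\{1,\nu^2/n\}\le(\nu^2/n)^\eta$ for $\nu\le n$, we get
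$$
\|\tilde\vartheta-\theta(|A|^2)\|_F\lesssim n^{1/2-\eta}+n^{1/2-s}=o(\eps_n).
$$
In particular, $\|\tilde\vartheta\|_{sp}\lesssim1$ by Lemma \ref{L:diag}(a).

Finally, write $\vartheta^n=\mathcal T\mathcal T^*$, where $\mathcal T:L_2(-\pi,\pi)\to\mathbb C^n$ has the kernel $e^{itx}A^0_{t,n}(x)$. Likewise $\tilde\vartheta=\tilde{\mathcal T}\tilde{\mathcal T}^*$ with the kernel $e^{itx}A((t-1)/n,x)$, $1\le t\le n$. By \eqref{eq:A0}, the squared Hilbert--Schmidt norm of $\mathcal T-\tilde{\mathcal T}$ is at most a constant times $(L^2+\|\partial_uA\|_2^2)/n$. Since $\tilde{\mathcal T}$ has bounded operator norm, $\|\vartheta^n-\tilde\vartheta\|_F\lesssim n^{-1/2}=o(\eps_n)$.\hfill$\square$

\medskip
\noindent{\it Proof of Lemma \ref{L:pilot}}: For $p>4$, let $\zeta:=(p-4)/(2p-4)$, so that $1/4=\zeta/2+(1-\zeta)/p$. As $s>1$ and $\zeta\to1/2$ for $p\to\infty$, we can fix $p\ge q$ and $\eta\in(0,1)$ with
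\begin{equation}\label{eq:expo}
s\zeta>(1+\eta)(1-\zeta).
\end{equation}
By \eqref{eq:LP}, $h^{[l]}(z)=\langle h,\phi_{l,z}\rangle$ with $\|\phi_{l,z}\|_2\lesssim2^l$. Put $\tilde Z^{[l]}(z):=\tilde Z(\phi_{l,z})$, which is a trigonometric polynomial in $z$. With $x_l:=2^l/\nu_n$, condition \eqref{eq:regular} gives
$$
\big(\E_f\|\tilde Z^{[l]}-(\log f)^{[l]}\|_p^p\big)^{1/p}\lesssim2^l/\sqrt n=\sigma_nx_l.
$$
Let $y_l:=\max\{x_l,1/x_l\}$, and define the contrast
$$
\mathcal K(f'):=\sum_{l\ge0}\frac{\|\tilde Z^{[l]}-(\log f')^{[l]}\|_p}{\sigma_nx_ly_l^\eta},\qquad f'\in W.
$$
Since $\sum_ly_l^{-\eta}\lesssim1$, Minkowski's inequality yields $\E_f\mathcal K(f)^p\lesssim1$. Almost surely, $\mathcal K$ is finite and continuous for the supremum norm. Fix a sequence which is dense in $W$ for this norm, and let $\hat f$ be its first element with $\mathcal K(\hat f)\le\inf_W\mathcal K+1$.

Put $g:=\log f-\log\hat f$ and $\mathcal M:=2\mathcal K(f)+1$. Then $\|g^{[l]}\|_p\le\mathcal M\sigma_nx_ly_l^\eta$ for all $l$. For $x_l\le1$, this gives $\|g^{[l]}\|_4\le\mathcal M\sigma_nx_l^{1-\eta}$. For $x_l>1$, we also use $\|g^{[l]}\|_2\lesssim2^{-ls}=\sigma_nx_l^{-s}$. By H\"older's inequality,
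$$
\|g^{[l]}\|_4\le\|g^{[l]}\|_2^\zeta\,\|g^{[l]}\|_p^{1-\zeta}\lesssim\mathcal M\sigma_nx_l^{-s\zeta+(1+\eta)(1-\zeta)}.
$$
By \eqref{eq:expo}, both geometric series are bounded, and $d(f,\hat f)\lesssim\mathcal M$.\hfill$\square$

\medskip
\noindent{\it Proof of Lemma \ref{L:change}}: The eigenvalues $\mu_j$ of $D_f^{-1/2}\Sigma_fD_f^{-1/2}$ lie in a fixed interval $[1/C,C]$, and $\sum_j(\mu_j-1)^2\lesssim1$ by Lemma \ref{L:diag}(a). Choose $r>1$ with $(r-1)C<r$. Then
$$
\E_{P_f^\circ}\Big(\frac{dP_f}{dP_f^\circ}\Big)^r=\prod_j\mu_j^{(1-r)/2}\big(r-(r-1)\mu_j\big)^{-1/2}.
$$
The logarithm of the $j$th factor is smooth in $\mu_j\in[1/C,C]$ and vanishes at $1$ together with its derivative. So the product is bounded, and H\"older's inequality gives the claim with $q=r/(r-1)$.\hfill$\square$

\medskip
\noindent{\it Proof of Lemma \ref{L:block}}: For a smooth, even and $2\pi$-periodic $\phi$, let $C(\phi)$ be the symmetric circulant $n'\times n'$-matrix with the eigenvalues $\phi(2\pi j/n')$. Its entries are $\sum_p\phi_{t-t'+pn'}$, and $C(\phi)C(\tilde\phi)=C(\phi\tilde\phi)$. Put $C_q:=C(\chi_q)$ and $\Psi:=\diag(\psi(t/n'))_{0\le t<n'}$. For $k=(r,q)$, let $H_k$ be the matrix $aC_q\Psi C_q$ placed on the $r$th strip of indices, $rn'\le t<(r+1)n'$.

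The ranges are orthogonal because $C_qC_{q'}=0$ for $q\ne q'$. Clearly $0\preceq H_k\preceq aI$. The rank of $H_k$ is $O(n'/\nu)=O(a^{-2})$, and
$$
\tr H_k=a\,\tr(\Psi)\,\tr(C_q^2)/n'\asymp an'/\nu\asymp a^{-1}.
$$
Hence $\tr H_k^2\le a\,\tr H_k\lesssim1$ and $\tr H_k^3\ge(\tr H_k)^3/(\mathrm{rank}\,H_k)^2\gtrsim a$.

Write $[\phi]^2:=\sum_jj^2\phi_j^2\asymp\|\phi'\|_2^2$ and $\phi^r:=\sum_q\omega_{(r,q)}\chi_q^2$. Then $[\chi_q]^2\lesssim\nu$ and $\sum_r[\phi^r]^2\lesssim K\nu$. The matrix $(\Theta(f_\omega)-I)/a$ has the entries $\sum_r\psi_r(\min\{t,t'\}/n)\phi^r_{t-t'}$. We turn it into $\sum_k\omega_kH_k/a$ in three steps. Each has a squared Frobenius error of order at most $K\nu/n'\asymp Ka^2$, which proves the lemma.

First, replace $\min\{t,t'\}$ by $t$. At most two values of $r$ contribute to each entry of the difference, and $\sum_t|\psi((t+j)/n')-\psi(t/n')|^2\lesssim j^2/n'$. So the error is $O(\sum_r[\phi^r]^2/n')$.

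Second, pass to the block diagonal matrix with the blocks $\Psi C(\phi^r)$. A nonzero row $t$ lies at distance at least $n'/4$ from the ends of its strip. The entries of the difference in this row are thus $\psi_r(t/n)$ times $\phi^r_j$ with $|j|\ge n'/4$, or times $-\sum_{p\ne0}\phi^r_{j+pn'}$ with $|j|\le3n'/4$. By the Cauchy--Schwarz inequality, their squares sum to $O([\phi^r]^2/n'^2)$. Summing over the rows gives $O(\sum_r[\phi^r]^2/n')$.

Third, we have
$$
\Psi C(\phi^r)-\sum_q\omega_{(r,q)}C_q\Psi C_q=\sum_q\omega_{(r,q)}(\Psi C_q-C_q\Psi)C_q.
$$
The summands are orthogonal for the Frobenius inner product, and $\|C_q\|_{sp}\le1$. Since $\psi$ is Lipschitz on the circle $\R/\mathbb Z$, the Cauchy--Schwarz inequality gives
$$
\|\Psi C_q-C_q\Psi\|_F^2\lesssim\frac1{n'}\sum_{|j|\le n'/2}j^2\Big|\sum_p(\chi_q)_{j+pn'}\Big|^2\lesssim\frac{[\chi_q]^2}{n'}\lesssim\frac\nu{n'}.
$$
There are at most $K$ such terms.\hfill$\square$

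\medskip
\noindent{\it Proof of Lemma \ref{L:asym}}: Let $\pi_0,\pi_1$ be the densities of $\N(0,I)$ and $\N(0,I+H_k)$, and let $\mu_j\in[0,a]$ be the eigenvalues of $H_k$. The Hellinger affinity
$$
\varrho=\int\sqrt{\pi_0\pi_1}=\prod_j(1+\mu_j)^{1/4}(1+\mu_j/2)^{-1/2}
$$
is bounded away from zero because $\sum_j\mu_j^2\lesssim1$. Under the Gaussian density $\sqrt{\pi_0\pi_1}/\varrho$, the log-likelihood ratio $\log(\pi_1/\pi_0)$ has the law of
$$
\Gamma:=\sum_j\big(\beta_j\xi_j^2-\mathrm{artanh}\,\beta_j\big),\qquad\beta_j:=\mu_j/(2+\mu_j),
$$
with independent standard normal $\xi_j$. With $y=\log((1-p)/p)$,
\begin{equation}\label{eq:Bayes}
r_k(p)=\int\min\{p\pi_1,(1-p)\pi_0\}=\frac{\varrho\,F(y)}{2\cosh(y/2)},\qquad F(y):=\E\,e^{-|\Gamma-y|/2}.
\end{equation}
For $\tau\ge0$, the characteristic function of $\Gamma$ is $\varphi(\tau)=|\varphi(\tau)|e^{-i\Phi(\tau)}$, where
$$
|\varphi(\tau)|\ge\exp\Big(-\tau^2\sum_j\beta_j^2\Big),\qquad\Phi(\tau)=\sum_j\big(\tau\,\mathrm{artanh}\,\beta_j-\tfrac12\arctan(2\tau\beta_j)\big).
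$$
As $\sum_j\beta_j^3\asymp a$, we have $a\tau\lesssim\Phi(\tau)\lesssim a(\tau+\tau^3)$. The function $e^{-|y|/2}$ has the Fourier transform $(1/4+\tau^2)^{-1}$, so
$$
\int_0^\infty\big(F(-y)-F(y)\big)\,y\,e^{-y^2/2}\,dy=\sqrt{\frac2\pi}\int_0^\infty\frac{\tau e^{-\tau^2/2}}{1/4+\tau^2}\,|\varphi(\tau)|\sin\Phi(\tau)\,d\tau.
$$
For a small constant $c>0$ and $\tau\le ca^{-1/3}$, we have $\Phi(\tau)\in[0,\pi/2]$. On this range the integrand on the right is nonnegative, and $\tau\in[0,1]$ contributes at least a constant times $a$. Larger $\tau$ contribute $o(a)$. Hence the left-hand side is $\gtrsim a$. By \eqref{eq:Bayes}, it is at most
$$
\frac2\varrho\,\sup_p|r_k(1-p)-r_k(p)|\int_0^\infty y\cosh(y/2)\,e^{-y^2/2}\,dy.
$$
The claim follows, after exchanging $p$ and $1-p$ if necessary.\hfill$\square$

\medskip
\noindent{\it Proof of Lemma \ref{L:Ber}}: By monotonicity we may assume $\beta_k'=\beta_k+\delta$. For $t\in[0,\delta]$, let $S^t$ be the sum with the parameters $\beta_k+t$, and let $S^t_{-k}$ be this sum without its $k$th term. Put $\mu:=\lfloor\sum_k\beta_k\rfloor$ and $w:=\lceil5\sqrt K\rceil$. Then
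$$
\frac d{dt}\sum_{\tau=\mu-w+1}^{\mu+w}\mathbb P(S^t\ge\tau)=\sum_k\mathbb P\big(\mu-w\le S^t_{-k}\le\mu+w-1\big).
$$
The mean of $S^t_{-k}$ is within $\sqrt K+2$ of $\mu$, and its variance is at most $K/4$. By Chebyshev's inequality, the right-hand side is at least $3K/4$. Integrate over $t\in[0,\delta]$ and pick the best of the $2w\le12\sqrt K$ values of $\tau$.\hfill$\square$

\end{document}
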